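\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\X{\mathbb X}
\def\HH{\mathbb H}
\def\cH{\mathcal H}
\def\cD{\mathcal D}
\def\cP{\mathcal P}
\def\To{\mathsf T}
\def\Sc{\mathfrak S}
\def\Tr{\operatorname{Tr}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\title[Half-wave and Szeg\H o equations]{One dimensional half-wave and Szeg\H o equations with nonlinearity of order five and beyond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the half-wave and Szeg\H o equations, on the line and on the circle, with nonlinearity $u|u|^p$, $3\le p<\frac92$. We show that $H^\sigma$ solutions, $\sigma>\frac12$, which are bounded in $H^{1/2}$ are global, and that their $L^\infty$ norm grows at most polynomially. In particular the quintic Szeg\H o equation and the defocusing quintic half-wave equation are globally well-posed for large data. Global existence was known up to the quartic nonlinearity, by a result of T.~Ozawa and N.~Visciglia.
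\end{abstract}

\maketitle

\section{Introduction}
\subsection{Statement of the main result}
Let $\X$ be $\R$ or $\T=\R/2\pi\mathbb Z$, let $D=-i\partial_x$, and let $\Pi$ be the projector on nonnegative frequencies. This paper deals with the half-wave equation
\begin{equation}\label{HW}
i\partial_tu=|D|u+\kappa u|u|^p,\qquad u(0)=u_0,\qquad (t,x)\in\R\times\X,
\end{equation}
and with the Szeg\H o equation
\begin{equation}\label{Sz}
i\partial_tu=\kappa\Pi(u|u|^p),\qquad u(0)=u_0=\Pi u_0,
\end{equation}
where $\kappa=\pm1$. Both are locally well-posed in $H^\sigma$ for $\sigma>\frac12$, within the limits set by the smoothness of the nonlinearity. The conservation laws bound the $H^{1/2}$ norm for \eqref{Sz}, and for \eqref{HW} if $\kappa=1$. But $H^{1/2}$ is not contained in $L^\infty$ and neither equation has any dispersion, so global regularity is a delicate question.

For $p=2$ it follows from the Br\'ezis--Gallou\"et inequality \cite{BG}; see \cite{GG1,Po1} for \eqref{Sz} and \cite{GG2,KLR} for \eqref{HW}. Ozawa and Visciglia \cite{OV} reached $p=3$ for \eqref{HW} on $\R$ with a modified energy, a device which goes back to \cite{Ts} (see also \cite{BGV,Th1}). Their energy grows at the rate $\|u\|_{L^\infty}^{p-1}\lesssim\log^{(p-1)/2}(2+\|u\|_{H^1})$, and the Gronwall argument closes only if $p\le3$. We know of no large data result in the literature for $p>3$, in particular for the quintic equations. We prove the following.

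\begin{theorem}\label{main}
Let $3\le p<\frac92$, $\kappa=\pm1$ and $\frac12<\sigma\le3$ (any $\sigma>\frac12$ if $p=4$). Let $u\in\mathcal C([0,T_{max});H^\sigma(\X))$ be a maximal solution of \eqref{HW} or \eqref{Sz} which is bounded in $H^{1/2}$. Then $T_{max}=\infty$, and for every $\varepsilon>0$ there is $C$ such that for all $t\geq0$
\begin{equation}\label{growth}
\|u(t)\|_{L^\infty}\le C(1+t)^{\frac7{18-4p}+\varepsilon},\qquad
\log\|u(t)\|_{H^\sigma}\le C(1+t)^{1+\frac{7p}{18-4p}+\varepsilon}.
\end{equation}
In particular \eqref{Sz}, and \eqref{HW} with $\kappa=1$, are globally well-posed in $H^\sigma$.
\end{theorem}

Thus the admissible degree of the nonlinearity goes from $4$ to any number below $\frac{11}2$. Already for $p=3$, \eqref{growth} improves the double exponential bound given by \cite{OV}. Some growth of the $H^\sigma$ norm is to be expected: for the cubic half-wave equation on $\T$, Thirouin \cite{Th1} proved the upper bound $e^{Ct^2}$ and Chen \cite{Ch} constructed solutions with exponential growth. We do not treat $p\ge\frac92$ or $\sigma=\frac12$, and we do not claim that our exponents are optimal.

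\subsection{The counting functional}
We do not try to lower the power $p-1$ in the energy estimate. We show instead that the solution cannot stay large for long at the places where its energy sits. The following formal computation explains why. Put
$$F(\zeta)=\zeta|\zeta|^p,\qquad g=\partial_\zeta F=\big(1+\tfrac p2\big)|\zeta|^p,\qquad \tilde g=\partial_{\bar\zeta}F,$$
let $\Pi_-=1-\Pi$, and define the Hankel and Toeplitz operators
$$\Gamma_f=\Pi f\Pi_-,\qquad \To_f=\Pi f\Pi,\qquad \To_f^-=\Pi_-f\Pi_- .$$
If $u$ solves \eqref{Sz}, the trapezoid rule for $F(u(x_2))-F(u(x_1))$ gives
$$i\kappa\,\partial_t\Gamma_u=\tfrac12\big(\To_{g(u)}\Gamma_u+\Gamma_u\To^-_{g(u)}\big)+R,$$
where $R$ is cubic in the oscillation of $u$. This is an approximate version of the Lax pairs found by G\'erard and Grellier \cite{GG1} and by Thirouin \cite{Th2} for the cubic and quadratic Szeg\H o equations. Pretend that $R=0$, that $\Gamma_u$ has finite rank $N$, and that its range contains the range of $\Gamma_{g(u)}$. If $Q$ is the projector on the range of $\Gamma_u$, the Helton--Howe formula \cite{HH} yields, for a real function $\chi(x)$,
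$$\frac d{dt}\Tr(\To_\chi Q)=-\frac{i\kappa}2\Tr[\To_\chi,\To_{g(u)}]=c\int_\X\chi'\,|u|^p\,dx,\qquad c\neq0.$$
So the time integral of $|u(t,x_1)|^p-|u(t,x_2)|^p$ is $O(N)$, for any two points. For rational solutions of the cubic Szeg\H o equation, this can be read off from the evolution law of the associated Blaschke product in \cite{GG1}.

Our equations have no known Lax pair, and the rank is infinite. We replace $Q$ by $K(1+K)^{-1}$, where $K=\lambda^2\Gamma_u\Gamma_u^*+\mu^2P$. The first term counts the singular values above $1/\lambda$. The operator $P$ adds the wave packets on which $u$ oscillates by more than $1/\mu$. It lowers the cost of $R$ from $\lambda$ to about $\lambda^{1/2}$, which is what carries us past $p=4$. We then use $\Tr(\To_\chi Q)$ as a weight in the $H^{1/2}$ energy, in the spirit of the interaction Morawetz estimates of \cite{CKSTT,PV}. The outcome is a bound for the norm
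$$\|f\|_{\cH}=\|\langle D\rangle^{1/2}\log(2+|D|)f\|_{L^2}.$$

\begin{theorem}\label{apriori}
Let $3\le p<\frac92$, $\frac12<\sigma<1$, $\varepsilon>0$, and let $u\in\mathcal C([0,T_0];H^\sigma)$ solve \eqref{HW} or \eqref{Sz}. Then
$$\sup_{t\in[0,T_0]}\|u(t)\|_\cH\le C(1+T_0)^{\frac7{9-2p}+\varepsilon},$$
where $C$ depends only on $p,\sigma,\varepsilon$ and on upper bounds for $\|u_0\|_{H^\sigma}$ and for $\sup_{[0,T_0]}\|u\|_{H^{1/2}}$.
\end{theorem}

\subsection{Notations}
We write $L^2_+=\Pi L^2$ and $\Delta_rf=f(\cdot+r)-f$. The trace class is $\Sc_1$ and the Hilbert--Schmidt class is $\Sc_2$. Points of $\HH=\X\times(0,\infty)$ are written $z=x+iy$, $z'=x'+iy'$, and
$$\Omega=\{z\in\HH: y\le1\},\quad d\nu=\frac{dx\,dy}{y^2},\quad s=\max\big(0,\log\tfrac1y\big),\quad I_z=[x-y,x+y].$$
Integrals over $\HH$ are taken with respect to $dx\,dy$ unless $d\nu$ is displayed. The Poisson extension of a function $f$ on $\X$ is denoted by $\cP f(z)$, or simply by $f(z)$. If $f\in L^2_+$ it is holomorphic, with derivative $f'$, and $f(z)=\langle f,k_z\rangle$ where $k_z\in L^2_+$ is the Szeg\H o kernel. We also use
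$$\alpha_z(x')=\frac1{2\pi i(x'-z)}\ \text{ on }\R,\qquad \alpha_z(x')=\frac1{2\pi(e^{i(x'-z)}-1)}\ \text{ on }\T.$$
This function has only negative frequencies, and
\begin{equation}\label{shift}
\Pi(f\alpha_z)=(f-f(z))\alpha_z,\qquad f\in L^2_+.
\end{equation}
For $z\in\Omega$, both $|\alpha_z(x')|$ and $|k_z(x')|$ are comparable to $(y+|x-x'|)^{-1}$, and the Poisson kernel is comparable to $y|\alpha_z|^2$.

\subsection{Plan of the paper}
Section~\ref{facts} collects estimates for Poisson extensions. In Section~\ref{reduction} both equations are reduced to one forced Szeg\H o equation at high frequency. Section~\ref{morawetz} contains the Morawetz estimate, and Theorems~\ref{apriori} and~\ref{main} are deduced from it in Section~\ref{proofs}. The approximate Lax equation for $K$, Proposition~\ref{lax}, is proved last, in Section~\ref{prooflax}.

\section{Some useful facts}\label{facts}
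By the Plancherel theorem,
\begin{equation}\label{norms}
\|f\|_\cH^2\sim\|f\|_{L^2}^2+\int_0^1\|\Delta_rf\|_{L^2}^2\log^2\big(\tfrac2r\big)\frac{dr}{r^2}
\sim\|f\|_{L^2}^2+\int_\HH(1+s)^2|\nabla f|^2 .
\end{equation}
Splitting $\|\hat f\|_{L^1}$ at frequency $2^j$ gives $\|f\|_{L^\infty}\lesssim j^{1/2}\|f\|_{H^{1/2}}+j^{-1/2}\|f\|_\cH$ for $j\geq1$. Hence we have the following form of the Br\'ezis--Gallou\"et inequality:
\begin{equation}\label{BG}
\|f\|_{L^\infty}^2\lesssim\|f\|_{H^{1/2}}\|f\|_\cH .
\end{equation}
From \eqref{norms} and \eqref{BG} we get
\begin{equation}\label{lip}
\|F(f_1)-F(f_2)\|_\cH\lesssim(\|f_1\|_\cH+\|f_2\|_\cH)^p\|f_1-f_2\|_\cH .
\end{equation}
We shall also use the bound $y|\nabla f(z)|\lesssim\|f\|_{H^{1/2}}$, and
\begin{equation}\label{hankel}
\|\Gamma_f\|_{\Sc_2}\lesssim\|f\|_{H^{1/2}},\qquad \|\Gamma_f\|^2_{\Sc_1}\lesssim\|f\|_{L^1}\|\partial_x^2f\|_{L^1}.
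\end{equation}
The second inequality follows from Peller's theorem $\|\Gamma_f\|_{\Sc_1}\lesssim\|f\|_{\dot B^1_{1,1}}$, see \cite[Chapter~6]{Pe}.

For $a>1$, $n\ge2$ and $z\in\Omega$ we measure the oscillation of $f$ near $I_z$ by
$$O_{a,n}[f](z)=y^{a-1}\int_\X|f(x')-f(z)|^n|\alpha_z(x')|^a\,dx'.$$
A weight $\mathfrak a>0$ on $\HH$ is called \emph{admissible} if $\mathfrak a(z)\le C(1+\operatorname{dist}(z,z'))^C\mathfrak a(z')$, where $\operatorname{dist}$ is the hyperbolic distance.

\begin{lemma}\label{osc}
We have $O_{a,n}[f]\lesssim\|f\|_{H^{1/2}}^n$. If $\mathfrak a$ is admissible and $n\tau\ge2$, then
\begin{equation}\label{ray}
\sup_{x\in\X}\int_0^1\big(\mathfrak a\,O_{a,n}[f]^\tau\big)(x+iy)\frac{dy}y\lesssim\|f\|_{H^{1/2}}^{n\tau-2}\int_\HH\mathfrak a|\nabla f|^2 .
\end{equation}
If moreover $(a-1)\tau>1$, then
\begin{equation}\label{area}
\int_\Omega\mathfrak a\,O_{a,n}[f]^\tau d\nu\lesssim\|f\|_{H^{1/2}}^{n\tau-2}\int_\HH\mathfrak a|\nabla f|^2 .
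\end{equation}
\end{lemma}

\begin{proof}
Let $\|f\|_{H^{1/2}}=1$. On $\T$ only bounded values of $y$ are needed below. Set $c=y|\nabla f|$, $B_z=\{z':|x'-x|\le4y,\ y'\le4y\}$ and
$$o(z)=\int_{B_z}(y'/y)^{1/n}|\nabla f(z')|^2dx'dy'\lesssim1 .$$
Let $e_j$ be the integral of $|\nabla f|^2$ over $B_z\cap\{2^{-j-2}y\le y'\le2^{-j+2}y\}$. For $2^{-j-1}y\le y'\le2^{-j}y$, the mean value inequality gives
$$\sup_{x'\in I_z}c(z')^2\lesssim e_j,\qquad y^{-1}\int_{I_z}c(z')^2dx'\lesssim2^{-j}e_j,$$
so that $y^{-1}\int_{I_z}c(z')^ndx'\lesssim2^{-j}e_j^{n/2}$. We join $x'\in I_z$ to $z$ by a vertical and a horizontal segment. By the Minkowski and Cauchy--Schwarz inequalities,
$$\Big(y^{-1}\int_{I_z}|f-f(z)|^n\Big)^{1/n}\lesssim\sum_{j\ge0}2^{-j/n}e_j^{1/2}\lesssim o(z)^{1/2}.$$
Similarly $|f(x+2iy)-f(z)|\lesssim o(z)^{1/2}$. Put $z_j=x+i2^jy$. Cutting $\X$ into dyadic annuli around $x$, we find
$$O_{a,n}[f](z)\lesssim\sum_{j\ge0}2^{-j(a-1)}\Big(\sum_{l\le j}o(z_l)^{1/2}\Big)^n .$$
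This proves the first claim. Since $o\lesssim1$ and $n\tau\ge2$, it also gives
$$O_{a,n}[f](z)^\tau\lesssim\sup_{j\geq0}2^{-j\gamma}o(z_j)^{n\tau/2}\lesssim\sum_{j\ge0}2^{-j\gamma}o(z_j),\qquad 0<\gamma<(a-1)\tau .$$
By Fubini's theorem and admissibility, both $\int\mathfrak a\,o\,dy/y$ (for fixed $x$) and $\int\mathfrak a\,o\,d\nu$ are $\lesssim\int_\HH\mathfrak a|\nabla f|^2$. Replacing $o(z)$ by $o(z_j)$ costs a factor $(1+j)^C$ in the first integral and $2^j(1+j)^C$ in the second. We sum in $j$, with $\gamma>1$ in the second case.
\end{proof}

For a fixed $q>2$ we set
$$\varrho[f](z)=O_{q,q}[f](z)^{1/q}=y^{1-1/q}\|(f-f(z))\alpha_z\|_{L^q}.$$
Lemma~\ref{osc} gives
\begin{equation}\label{rho}
\varrho[f]\lesssim\|f\|_{H^{1/2}},\qquad\int_\Omega\mathfrak a\,\varrho[f]^2d\nu\lesssim\int_\HH\mathfrak a|\nabla f|^2 .
\end{equation}

\begin{lemma}\label{holo}
Let $V\in H^{1/2}\cap L^2_+$ and $\varrho=\varrho[V]$. If $z,z'\in\Omega$, $x'\in I_z$ and $y'\le2y$, then
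\begin{gather*}
y|V'(z)|\lesssim\varrho(z)\lesssim(y/y')^{1-1/q}\varrho(z'),\\
y^{-1/q}\|V(\cdot+iy')-V(z)\|_{L^q(I_z)}\lesssim\varrho(z).
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{shift}, $h=(V-V(z))\alpha_z$ lies in the Hardy space of exponent $q$, and $2\pi ih(z)=V'(z)$. The first inequality follows from $|h(z)|\lesssim y^{-1/q}\|h\|_{L^q}$. The third follows from $\|h(\cdot+iy')\|_{L^q}\le\|h\|_{L^q}$, because the holomorphic function $1/\alpha_z$ is $O(y)$ on $I_z+iy'$. For the second we write $h=\Pi((V-V(z'))\alpha_z)$, and use $|\alpha_z|\lesssim|\alpha_{z'}|$ and the $L^q$ boundedness of $\Pi$.
\end{proof}

\section{Reduction to a forced Szeg\H o equation}\label{reduction}
From now on $u$ is as in Theorem~\ref{apriori}, and time integrals are over $[0,T_0]$. We fix $\delta\in(0,\frac12)$ and put
$$q=\frac{28}\delta,\qquad T=1+T_0,\qquad S=10+T+\sup_{[0,T_0]}\|u\|_\cH,\qquad M=S^{C_0},$$
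where $C_0\ge7q$ is large, depending on $p,\sigma,\delta$. Implicit constants may depend on $\delta$ and on the quantities listed in Theorem~\ref{apriori}, but not on $T$ or $S$. The letter $\ell$ stands for a power of $\log S$, which may change from line to line.

If $f$ has spectrum in $[-2M,2M]$ and $\|f\|_{H^{1/2}}\lesssim\ell$, then $\|f\|_{L^\infty}\lesssim\ell$, and for each fixed $C$ the Plancherel theorem gives
\begin{equation}\label{low}
\int_\HH(1+s)^C|\nabla f|^2\lesssim\ell,\qquad\int_{y\le M^{-2}}(1+s)^C|\nabla f|^2\lesssim\ell M^{-1}.
\end{equation}
If $\|f\|_{H^{1/2}}\lesssim1$ and $2\le n<\infty$, the embedding $H^{1/2-1/n}\subset L^n$ gives
\begin{equation}\label{high}
\|\Delta_rf\|_{L^n}^n\lesssim|r|,\qquad\|1_{|D|\ge M}f\|_{L^n}^n\lesssim M^{-1}.
\end{equation}

For small data, \eqref{Sz} is known to be the resonant part of \eqref{HW} in the cubic case \cite{GG2,Po2}. The next proposition is a large data, high frequency counterpart of this fact.

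\begin{prop}\label{red}
There are $V,b,f\in\mathcal C([0,T_0];H^\sigma)$ and $e\in\mathcal C([0,T_0];\cH\cap L^2_+)$ such that, with $w=V+b$,
\begin{equation}\label{forced}
i\partial_tV=\kappa\Pi\big(F(w)-f\big)+e.
\end{equation}
The spectrum of $V$ is in $[M,\infty)$, those of $b$ and $f$ are in $[-2M,2M]$, and
\begin{gather}
\|V\|_{H^{1/2}}+\|b\|_{H^{1/2}}\lesssim1,\qquad\|V\|_\cH\lesssim S,\qquad\|\Pi u\|_\cH\lesssim\|V\|_\cH+\ell,\label{r1}\\
\|V(0)\|_\cH+\int\|e\|_\cH\,dt\lesssim S^{-30},\label{r2}\\
\|f\|_{H^{1/2}}+\|\Gamma_{f-F(b)}\|_{\Sc_1}\lesssim\ell .\label{r3}
\end{gather}
\end{prop}

\begin{proof}
Let $\eta$ be smooth, real and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $H=(1-\eta(D/M))\Pi$. In this proof the exponents $C$ in $S^C$ do not depend on $C_0$.

Suppose that $u$ solves \eqref{HW}. Set $U(t,x)=u(t,x+t)$, $v=\Pi U$ and $h=\Pi_-U$, so that
\begin{equation}\label{transport}
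\partial_tv=-i\kappa\Pi F(U),\qquad(\partial_t-2\partial_x)h=-i\kappa\Pi_-F(U).
\end{equation}
Write $v=v^\flat+v^\sharp$ and $h=h^\flat+h^\sharp$, where $\flat$ keeps the frequencies $|\xi|\le M^{1/2}$. Let $w_1=v+h^\flat$, $w_2=v^\flat+h$, and
$$V=Hv+\kappa(2D)^{-1}HF(w_2),\qquad b=\eta(D/M)w_1,\qquad f=\eta(D/M)F(w_1).$$
Then $w_1-b=Hv$, and \eqref{forced} holds with
$$e=\kappa HZ+i\kappa(2D)^{-1}H(\partial_t-2\partial_x)F(w_2)+\kappa\Pi\big(F(w_1)-F(w)\big),$$
where $Z=F(U)-F(w_1)-F(w_2)$. If $u$ solves \eqref{Sz}, we take $v=w_1=u$, $V=Hv$, $e=0$ and the same $b,f$.

By \eqref{lip}, $\|V-Hv\|_\cH=\|w-w_1\|_\cH\lesssim S^CM^{-1}$. For $C_0$ large this gives \eqref{r1}. It also gives the bound on $V(0)$, since $u_0\in H^\sigma$.

\smallskip\noindent\emph{First step: estimate of $e$.}
The third term of $e$ is $O(S^CM^{-1})$ in $\cH$. By \eqref{transport} we have $\|(\partial_t-2\partial_x)w_2\|_{L^2}\lesssim M^{1/4}$, so the second term is $O(S^CM^{-1/4})$ in $\cH$.

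For the first term we use that $v$ and $h$ travel with different speeds. For a bounded Fourier multiplier $\mathsf m$ let $n(\mathsf m)=\|\mathsf mu_0\|_{L^2}+\int\|\mathsf mF(u)\|_{L^2}dt$. Integrating \eqref{transport} along characteristics, we get $|\mathsf m_1v(t,x)|\le a_1(x)$ and $|\mathsf m_2h(t,x)|\le a_2(x+2t)$, with $\|a_j\|_{L^2}\le n(\mathsf m_j)$. Therefore
\begin{equation}\label{bil}
\|\mathsf m_1v\cdot\mathsf m_2h\|_{L^2_{t,x}}\lesssim T^{1/2}n(\mathsf m_1)n(\mathsf m_2).
\end{equation}
By \eqref{norms}, \eqref{lip} and the Minkowski inequality,
$$n(\Delta_r)\lesssim S^Cr^{1/2},\quad n(1_{|D|>M^{1/2}})\lesssim S^CM^{-1/4},\quad\int_0^1n(\Delta_r)^2\log^2\big(\tfrac2r\big)\frac{dr}{r^2}\lesssim S^C.$$
All the functions involved are $O(S)$ in $L^\infty$, and $F$ is $C^2$. Up to an error $O(S^C|\Delta_rv||\Delta_rh|)$, the increment $\Delta_rF(U)$ equals
$$\big(F(U+\Delta_rv)-F(U)\big)+\big(F(U+\Delta_rh)-F(U)\big).$$
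Comparing these two brackets with $\Delta_rF(w_1)$ and $\Delta_rF(w_2)$, we find
$$|\Delta_rZ|\lesssim S^C\big(|\Delta_rv||\Delta_rh|+|h^\sharp||\Delta_rv|+|v^\sharp||\Delta_rh|+|\Delta_rv^\flat|+|\Delta_rh^\flat|\big).$$
By \eqref{bil}, $\|\Delta_rZ\|_{L^2_{t,x}}\lesssim S^C(M^{-1/4}n(\Delta_r)+M^{1/4}r)$ for $0<r\le1/M$. Since $H$ vanishes on frequencies below $M$,
$$\int\|HZ\|_\cH^2dt\lesssim\int_0^{1/M}\|\Delta_rZ\|_{L^2_{t,x}}^2\log^2\big(\tfrac2r\big)\frac{dr}{r^2}\lesssim S^CM^{-1/2}.$$
This proves \eqref{r2} for $C_0$ large.

\smallskip\noindent\emph{Second step: proof of \eqref{r3}.}
By \eqref{high},
$$\|f\|_{H^{1/2}}\lesssim\|F(b)\|_{H^{1/2}}+M^{1/2}\|F(w_1)-F(b)\|_{L^2}\lesssim\ell .$$
The function $f-F(b)$ is a commutator of the type considered in \cite{CET}. Let $\check\eta_M$ be the kernel of $\eta(D/M)$ and
$$\theta_r(x)=F(w_1(x-r))-F(b(x))-dF(b(x))\big(w_1(x-r)-b(x)\big).$$
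Taylor's formula and \eqref{high} give $\|\theta_r\|_{L^1}\lesssim\ell(|r|+M^{-1})$. Moreover
\begin{gather*}
f-F(b)=\int_\R\check\eta_M(r)\theta_r\,dr,\\
\partial_x^2(f-F(b))=\int_\R\check\eta_M''(r)\theta_r\,dr-d^2F(b)(\partial_xb,\partial_xb).
\end{gather*}
The $L^1$ norms of these functions are $O(\ell M^{-1})$ and $O(\ell M)$, and we apply \eqref{hankel}.
\end{proof}

\section{Modified energies and the Morawetz estimate}\label{morawetz}
We introduce
$$A(t,z)=1+|w(t,z)|,\qquad G=\cP(g(w)),\qquad\omega=1+\frac sS,$$
$$J_\theta(t)=\int_\HH\omega A^\theta\big(|V'|^2+|\nabla b|^2\big).$$
Since $y|\nabla w|\lesssim1$, products of powers of $A$, $\omega$ and $1+s$ are admissible, with uniform constants, and $A\lesssim1+s$. By Jensen's inequality $A^p\lesssim1+G$. From \eqref{norms}, \eqref{low} and \eqref{r1} we get
\begin{equation}\label{tail}
J_0\lesssim1,\qquad\int_{s\ge W}\omega|V'|^2\lesssim\min(1,S/W)\quad\text{for }W\ge1.
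\end{equation}
Our aim is to bound $\int J_p\,dt$. We begin with a local form of the conservation of the $H^{1/2}$ norm. As in \cite{OV}, one power of the amplitude is saved. It is important here that only the gradient of the weight enters the main term.

\begin{prop}\label{flux}
Let $\Psi(t,z)$ be real, locally Lipschitz in $z$, and zero for $y\ge M^{-2}$. Assume that $|\Psi|\lesssim S^{20}(1+s)^2$ and $y|\nabla\Psi|\le L\omega$. Then
$$\int\Big|\Re\int_\HH\Psi\,\partial_tV'\,\overline{V'}\Big|dt\lesssim L\int J_{p-1}\,dt+T.$$
\end{prop}

\begin{proof}
Let $\Theta(z)=\cP(F(w))(z)-F(w(z))$. We expand $F$ at $w(z)$. The linear term has zero Poisson average, so
$$|\Theta|\lesssim A^{p-1}\big(O_{2,2}[w]+O_{2,p+1}[w]\big).$$
Since $V$ is holomorphic, \eqref{forced} gives
$$i\kappa\,\partial_tV'=g(w(z))V'+\partial_z\Theta+O\big(A^p|\nabla b|+|\nabla f|+|e'|\big).$$
The first term does not contribute, because $g$ is real. By \eqref{norms} and \eqref{low}, the last one contributes $O(S^{20}\ell M^{-1/2}+S^{21}\|e\|_\cH)$, whose time integral is $O(T)$.

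In the second term we integrate by parts, using $\partial_z\overline{V'}=0$. There is no boundary term at $y=0$. Indeed, for fixed $t$, we have $|V'|=O(y^{\sigma-3/2})$ and
$$\int_\X|\Theta|\,dx\lesssim\|w\|_{L^\infty}^{p-1}\int_\X\big(\cP|w|^2-|\cP w|^2\big)dx=O(y).$$
What remains is at most $L\int_\Omega\omega\,|\Theta|\,y|V'|\,d\nu$. This is $\lesssim LJ_{p-1}$, by the Cauchy--Schwarz inequality and \eqref{area} with $\tau=2$.
\end{proof}

Next we define the counting operator. Let $1\le\lambda,\mu\le S^7$, $\Gamma=\Gamma_V$ and $\varrho=\varrho[V]$. Define $P\ge0$ on $L^2_+$ by
$$\langle P\psi,\psi\rangle=\int_\Omega\varrho(z)^2\,y|\psi(z)|^2\,d\nu,$$
and set
$$K=\lambda^2\Gamma\Gamma^*+\mu^2P,\qquad E=(1+K)^{-1/2},\qquad Q=1-E^2 .$$
Then $0\le Q\le K$, $\|E\|\le1$, $\|E\Gamma\|\le\lambda^{-1}$ and $\|EPE\|\le\mu^{-2}$. By \eqref{hankel} and \eqref{rho}, $\Tr K\lesssim(\lambda^2+\mu^2)\|V\|_{H^{1/2}}^2$. Since $V$ is $C^1$ in time with values in $H^{1/2}$ and $|\partial_t\varrho|\le\varrho[\partial_tV]$, the same estimates show that $K$ is the primitive of a bounded $\Sc_1$ valued function. Time derivatives below are taken for almost every $t$.

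\begin{prop}\label{lax}
The operator $\cD=\partial_tK+\frac{i\kappa}2[\To_{g(w)},K]$ satisfies
$$\|E\cD E\|_{\Sc_1}\lesssim S^\delta\Big(\mu J_{p-1}+\frac\lambda\mu J_{p-2}\Big)+\ell(\lambda+\mu^2)+S^{14}\|e\|_\cH .$$
\end{prop}

We postpone the proof to Section~\ref{prooflax}. From $\partial_tQ=E^2(\partial_tK)E^2$ we obtain
\begin{equation}\label{Q}
\partial_tQ=-\tfrac{i\kappa}2[\To_{g(w)},Q]+E^2\cD E^2 .
\end{equation}
By \eqref{r2}, $\Tr Q(0)\lesssim1$. Hence
\begin{equation}\label{N}
N:=\sup_{[0,T_0]}\Tr Q\lesssim\min\Big(\lambda^2+\mu^2,\ 1+\int\|E\cD E\|_{\Sc_1}dt\Big).
\end{equation}

\begin{prop}\label{hall}
There is a real function $\Phi(t,z)$, $z\in\Omega$, with $\Phi(t,x+i)=0$ and $|\Phi|+y|\partial_x\Phi|\lesssim N$, such that for $z_j=x+iy_j$, $0<y_1\le y_2\le1$,
\begin{multline*}
\big|\partial_t\big(\Phi(z_1)-\Phi(z_2)\big)-G(z_1)+G(z_2)\big|\\
\lesssim\frac1\lambda\int_{y_1}^{y_2}A(x+iy)^{p-1}\frac{dy}y+\|E\cD E\|_{\Sc_1}+J_{p-2}+\ell .
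\end{multline*}
\end{prop}

\begin{proof}
Let
$$\chi_z=-8\pi\kappa\int_y^1\Im\alpha_{x+iy'}\,dy',\qquad\Phi(z)=\Tr(\To_{\chi_z}Q).$$
On $\R$ we have $2\pi\Im\alpha_z(x')=(x-x')/|x'-z|^2$. On $\T$ this holds up to a bounded term, for $|x-x'|\le\pi$. Thus $\|\chi_z\|_{L^\infty}+y\|\partial_x\chi_z\|_{L^\infty}\lesssim1$, which gives the bounds on $\Phi$.

By \eqref{shift}, the commutator of $\To_{\alpha_z}$ and $\To_{g(w)}$ has rank at most one:
$$[\To_{\alpha_z},\To_{g(w)}]\psi=\psi(z)\,\Pi(g(w)\alpha_z).$$
Again by \eqref{shift}, the value of $\Pi(g(w)\alpha_z)$ at $z$ is $(2\pi i)^{-1}\partial_zG(z)$. Hence
$$\Tr\big([\To_{\alpha_z},\To_{g(w)}]Q\big)=\frac1{2\pi i}\partial_zG(z)-\mathcal R(z),\qquad\mathcal R(z)=\langle g(w)\alpha_z,E^2k_z\rangle .$$
We insert this in \eqref{Q} and use $\Im\partial_zG=-\frac12\partial_yG$. We get
\begin{multline*}
\partial_t\big(\Phi(z_1)-\Phi(z_2)\big)=G(z_1)-G(z_2)-4\pi\int_{y_1}^{y_2}\Re\mathcal R(x+iy)\,dy\\
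+\Tr\big(\To_{\chi_{z_1}-\chi_{z_2}}E^2\cD E^2\big).
\end{multline*}
The last term is $O(\|E\cD E\|_{\Sc_1})$.

To estimate $\mathcal R(z)$ we expand $g$ to first order at $w(z)$. The functions $\alpha_z$ and $\overline V\alpha_z$ are orthogonal to $L^2_+$, while
$$|\langle V\alpha_z,E^2k_z\rangle|=|\langle E\Gamma\alpha_z,Ek_z\rangle|\lesssim(\lambda y)^{-1}.$$
The term linear in $b-b(z)$ and the Taylor remainder are estimated by the Cauchy--Schwarz inequality. Thus
$$y|\mathcal R|\lesssim\lambda^{-1}A^{p-1}+A^{p-1}O_{2,2}[b]^{1/2}+A^{p-2}\big(O_{2,4}[w]+O_{2,2p}[w]\big)^{1/2}.$$
We integrate against $dy/y$. The third term gives $O(J_{p-2})$, by \eqref{ray}. From $|b(x')-b(z)|\lesssim\min(\ell,M|x'-z|)$ we get $O_{2,2}[b]\lesssim\ell\min(1,My)$. Since $A\lesssim1+s$, the second term gives $O(\ell)$.
\end{proof}

We can now prove the main estimate of the paper.

\begin{prop}\label{mor}
There is $\Lambda\ge1$ such that $\int J_\theta\,dt\lesssim T\Lambda^\theta$ for $0\le\theta\le p$, and
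$$\Lambda\lesssim S^{C\delta}\big(S^{1/4}+T^{\frac2{9-2p}}\big),$$
where $C$ depends only on $p$.
\end{prop}

\begin{proof}
For $l\ge0$ let $z^{(l)}=x+i\min(1,e^ly)$. For a function $\phi$ on $\Omega$ and $W\geq1$ let
$$[\phi]_W(z)=\frac1W\int_W^{2W}\phi(z^{(l)})\,dl .$$
Here $W$ runs over the powers of two between $W_0\in[2\log M,4\log M)$ and $W_1\in[S^6,2S^6)$. We may assume that $S$ is larger than any given constant, since $A\lesssim S$. Define
$$Y_W=\int\!\!\int_\HH\omega\,[G]_W|V'|^2\,dt,\qquad T\Lambda^p=T+\int J_p\,dt+\max_WY_W .$$
The bounds on $\int J_\theta\,dt$ follow from \eqref{tail} and the H\"older inequality.

\smallskip\noindent\emph{First step: the extreme values of $W$.}
We have $A(z)\lesssim A(z^{(l)})+l$, so $A^p\lesssim\ell+[G]_{W_0}$. Together with \eqref{low} this gives $\int J_p\,dt\lesssim\ell T+Y_{W_0}$. Next, $[G]_{W_1}(z)=G(x+i)\lesssim1$ if $s\le W_1$, and $G\lesssim S^5$ everywhere. By \eqref{tail}, $Y_{W_1}\lesssim T$. Therefore
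\begin{equation}\label{tele}
T\Lambda^p\lesssim\ell T+\sum_{W_0\le W<W_1}|Y_W-Y_{2W}| .
\end{equation}

\smallskip\noindent\emph{Second step: the modified energy.}
Fix $W<W_1$ and apply Propositions~\ref{lax} and~\ref{hall} with
$$\lambda=1+\frac{S^\delta W}\Lambda,\qquad\mu=1+\frac{W^{1/2}}\Lambda .$$
By Proposition~\ref{lax} and \eqref{r2},
\begin{equation}\label{X}
X:=\int\big(\|E\cD E\|_{\Sc_1}+J_{p-2}+\ell\big)dt\lesssim S^{2\delta}T\Big(\Lambda^{p-1}+W^{1/2}\Lambda^{p-2}+\frac W\Lambda\Big).
\end{equation}
Consider the modified energy
$$\mathcal E_W(t)=\int_\HH\omega\,\Phi_W|V'|^2,\qquad\Phi_W=[\Phi]_W-[\Phi]_{2W}.$$
The function $\Phi_W$ vanishes for $s\le W$, and in particular for $y\ge M^{-2}$. We have $|\Phi_W|\lesssim N\lesssim S^{14}$ and
$$y|\partial_x[\Phi]_W|\lesssim e^{-W}N,\qquad y\partial_y[\Phi]_W=W^{-1}\big(\Phi(z^{(2W)})-\Phi(z^{(W)})\big).$$
Also $y|\nabla\omega|\le1/S\le\omega/W$ for $s\ge W$. Hence Proposition~\ref{flux} applies to $\Psi=\omega\Phi_W$, with $L\lesssim N/W$.

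Since $\Phi_W(z)=W^{-1}\int_W^{2W}(\Phi(z^{(l)})-\Phi(z^{(2l)}))\,dl$ and $A^p\lesssim1+G$, Proposition~\ref{hall} gives
\begin{multline*}
\big|\partial_t\Phi_W-[G]_W+[G]_{2W}\big|\lesssim\frac W\lambda\big(1+[G]_W+[G]_{2W}\big)^{\frac{p-1}p}\\
+1_{s\ge W}\big(\|E\cD E\|_{\Sc_1}+J_{p-2}+\ell\big).
\end{multline*}
We integrate $\frac d{dt}\mathcal E_W$ over $[0,T_0]$. By \eqref{tail} and \eqref{N}, $|\mathcal E_W|\lesssim\min(1,S/W)X$. Using \eqref{tail} once more and the H\"older inequality, we obtain
\begin{equation}\label{step}
|Y_W-Y_{2W}|\lesssim\min\Big(1,\frac SW\Big)X+\Big(\frac W\lambda+\frac NW+1\Big)T\Lambda^{p-1}.
\end{equation}

\smallskip\noindent\emph{Third step: conclusion.}
We have $W/\lambda\le S^{-\delta}\Lambda$ and, by \eqref{X},
$$\min(1,S/W)X\lesssim S^{2\delta}T\big(\Lambda^{p-1}+S^{1/2}\Lambda^{p-2}+S/\Lambda\big).$$
By \eqref{N}, $N\lesssim\min(S^{2\delta}(1+W^2/\Lambda^2),X)$. If $W\le\Lambda^2$, this gives $N/W\lesssim S^{2\delta}$. If $W\ge\Lambda^2$, we use $\min(a_1,a_2)\le a_1^{1/3}a_2^{2/3}$ and find
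$$\frac NW\lesssim S^{2\delta}\Big(\min\Big(\frac W{\Lambda^2},\frac{T\Lambda^{p-2}}{W^{1/2}}\Big)+\frac T\Lambda\Big)\le S^{2\delta}\Big(T^{2/3}\Lambda^{\frac{2p-6}3}+\frac T\Lambda\Big).$$
The sum in \eqref{tele} has $O(\log S)$ terms. We insert \eqref{step} and divide by $T\Lambda^{p-1}$:
$$\Lambda\lesssim S^{-\delta}(\log S)\Lambda+S^{3\delta}\Big(1+\frac{S^{1/2}}\Lambda+\frac S{\Lambda^p}+\frac T\Lambda+T^{2/3}\Lambda^{\frac{2p-6}3}\Big).$$
The first term is absorbed on the left for $S$ large. Since $p<\frac92$, we have $\frac{2p-6}3<1$, and therefore
$$\Lambda\lesssim S^{C\delta}\big(S^{1/4}+S^{\frac1{p+1}}+T^{1/2}+T^{\frac2{9-2p}}\big).$$
As $p\ge3$, the second and third terms can be dropped.
\end{proof}

\section{Proof of Theorems \ref{apriori} and \ref{main}}\label{proofs}
\subsection{Proof of Theorem \ref{apriori}}
We apply Proposition~\ref{flux} with $\Psi=(s-2\log M)_+^2$ and $L=2S$. By \eqref{norms}, \eqref{r1}, \eqref{r2} and Proposition~\ref{mor},
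$$\sup_{[0,T_0]}\|\Pi u\|_\cH^2\lesssim\ell+ST\Lambda^{p-1}\lesssim S^{1+C\delta}\big(TS^{\frac{p-1}4}+T^{\frac7{9-2p}}\big).$$
In the case of \eqref{HW}, $u(t,-x)$ is also a solution, so $\Pi_-u$ obeys the same bound. Recalling the definition of $S$, we get
$$S^{1-C\delta}\lesssim TS^{\frac{p-1}4}+T^{\frac7{9-2p}} .$$
Since $\frac4{5-p}\le\frac7{9-2p}$, this gives $S\lesssim T^{\frac7{9-2p}+\varepsilon}$ if $\delta$ is small enough in terms of $p$ and $\varepsilon$. \qed

\subsection{Proof of Theorem \ref{main}}
We apply Theorem~\ref{apriori}, with $\min(\sigma,\frac34)$ in place of $\sigma$, on each $[0,T_0]\subset[0,T_{max})$. With \eqref{BG} it gives the first bound in \eqref{growth} on $[0,T_{max})$. The Duhamel formula and the tame estimate $\|F(u)\|_{H^\sigma}\lesssim\|u\|_{L^\infty}^p\|u\|_{H^\sigma}$ give
$$\|u(t)\|_{H^\sigma}\le\|u_0\|_{H^\sigma}\exp\Big(C\int_0^t\|u(t')\|_{L^\infty}^pdt'\Big).$$
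This yields the second bound, and so $T_{max}=\infty$. The $H^{1/2}$ norm is controlled by mass and momentum for \eqref{Sz}, and by mass and energy for \eqref{HW} with $\kappa=1$. Negative times are covered by the symmetry $u(t,x)\mapsto\bar u(-t,-x)$. \qed

\section{Proof of Proposition \ref{lax}}\label{prooflax}
We write $\beta=\varrho[b]$ and $B=\frac12\To_{g(w)}$. By \eqref{rho} and \eqref{low},
\begin{equation}\label{beta}
\varrho+\beta\lesssim1,\qquad\int_\Omega A^\theta(\varrho^2+\beta^2)\,d\nu\lesssim J_\theta,\qquad\int_\Omega A^{2p}\beta^2d\nu\lesssim\ell .
\end{equation}
Note also that $\mu^{4/q}\le S^\delta$. We split $\cD=\mu^2\cD_1+\lambda^2\cD_2$, where
$$\cD_1=\partial_tP+i\kappa[B,P],\qquad\cD_2=\partial_t(\Gamma\Gamma^*)+i\kappa[B,\Gamma\Gamma^*].$$
If $\psi=E\psi_0$ with $\|\psi_0\|_{L^2}\le1$, then
\begin{equation}\label{psi}
\|\psi\|_{L^2}\le1,\qquad\int_0^1\|(\varrho\psi)(\cdot+iy)\|_{L^2}^2\frac{dy}y=\langle P\psi,\psi\rangle\le\mu^{-2}.
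\end{equation}

\subsection{Estimate of $\cD_1$}
Let $\hat k_z=y^{1/2}k_z$, so that $\|\hat k_z\|_{L^2}\lesssim1$ and $P=\int_\Omega\varrho^2\langle\cdot,\hat k_z\rangle\hat k_z\,d\nu$. We claim that
\begin{equation}\label{theta}
\mu\varrho(z)\|E\hat k_z\|_{L^2}\lesssim\vartheta(z):=\min(1,\mu\varrho(z)).
\end{equation}
Only the bound by $1$ needs a proof. For $y\le\frac12$ we apply the mean value inequality to $\psi$ on the disc $|z'-z|\le y/2$, where $\varrho(z)\lesssim\varrho(z')$ by Lemma~\ref{holo}. Then \eqref{psi} gives $\varrho(z)y^{1/2}|\psi(z)|\lesssim\mu^{-1}$, which is the claim by duality. For $y\ge\frac12$, \eqref{high} gives $\varrho(z)\lesssim\|V\|_{L^q}\lesssim M^{-1/q}\le\mu^{-1}$.

In the commutator of $B$ with $\langle\cdot,\hat k_z\rangle\hat k_z$ we may subtract from $B$ the real number $\frac12g(w(z))$. We have
$$\|(g(w)-g(w(z)))\hat k_z\|_{L^2}\lesssim A^{p-1}m_1,\qquad m_1=\big(O_{2,2}[w]+O_{2,2p}[w]\big)^{1/2}.$$
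So \eqref{theta} implies
\begin{equation}\label{D1}
\mu^2\|E\cD_1E\|_{\Sc_1}\lesssim\mu\int_\Omega\vartheta\big(|\partial_t\varrho|+A^{p-1}\varrho\,m_1\big)d\nu .
\end{equation}

Recall that $\varrho(z)=y^{1-1/q}\|\Pi(V\alpha_z)\|_{L^q}$. By \eqref{forced},
$$i\kappa\,\partial_t\Pi(V\alpha_z)=\Pi(F(w)\alpha_z)+\Pi\big((\kappa e-\Pi f)\alpha_z\big).$$
We expand $F$ to first order at $w(z)$. The constant term and the term in $\overline{V-V(z)}$ are annihilated by $\Pi$. The term in $V-V(z)$ gives $g(w(z))\Pi(V\alpha_z)$. It only rotates $\Pi(V\alpha_z)$ and does not change its norm. Hence
$$|\partial_t\varrho|\lesssim A^{p-1}m_2+A^p\beta+\varrho[\Pi f]+\varrho[e],\qquad m_2=\big(O_{q,2q}[w]+O_{q,(p+1)q}[w]\big)^{1/q}.$$
For the last three terms we use $\vartheta\le\mu\varrho$ and the Cauchy--Schwarz inequality. By \eqref{rho}, \eqref{r3} and \eqref{beta}, they contribute $O(\mu^2(\ell+\|e\|_\cH))$ to \eqref{D1}.

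For the other terms we also use $\vartheta\le(\mu\varrho)^{2/q}$. Distinguishing the cases $\mu m_2\le\varrho$ and $\mu m_2>\varrho$ in the first inequality, we get
$$\vartheta m_2\le\varrho^2+\mu^{4/q}m_2^{1+2/q},\qquad\vartheta\varrho\,m_1\le\mu^{2/q}\big(\varrho^{2+2/q}+m_1^{2+2/q}\big).$$
Estimate \eqref{area} applies to $m_1^{2+2/q}$, and also to $m_2^{1+2/q}$ because $(1-\frac1q)(1+\frac2q)>1$. We conclude that
\begin{equation}\label{D1final}
\mu^2\|E\cD_1E\|_{\Sc_1}\lesssim S^\delta\mu J_{p-1}+\mu^2(\ell+\|e\|_\cH).
\end{equation}

\subsection{The action of $E$ on functions of $V$}
Fix a real, even, nonzero $\varphi\in C_c^\infty(-1,1)$, and put
$$\varphi_z=y^{-1/2}\varphi\Big(\frac{\cdot-x}y\Big),\qquad\tilde\varphi_z=y^{-1/2}\varphi'\Big(\frac{\cdot-x}y\Big).$$
We say that a $C^1$ function $\Xi$ on $\mathbb C$ has \emph{order} $j\in\{1,2,3\}$ if
$$|\Xi(\zeta)|+|\zeta||\nabla\Xi(\zeta)|\lesssim|\zeta|^j(1+|\zeta|)^p,$$
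and order $0$ if $\Xi=1$. The next lemma is the reason for including $P$ in $K$: it trades one power of $\varrho$ for $\mu^{-1}$.

\begin{lemma}\label{gain}
If $\Xi$ has order $j$ and $z\in\Omega$, then
$$\varrho(z)\big\|E\Pi\big(\Xi(V-V(z))\varphi_z\big)\big\|_{L^2}\lesssim S^\delta\mu^{-1}\varrho(z)^j .$$
\end{lemma}

\begin{proof}
We may assume that $\varrho(z)>0$. Let $\psi$ be as in \eqref{psi}, and put $n(y')=\|(\varrho\psi)(\cdot+iy')\|_{L^2}$. We extend $\Xi(V-V(z))\varphi_z$ to $I_z\times[0,y]$ as
$$\Xi\big(V(z')-V(z)\big)\varphi_z(x')(1-y'/y).$$
Since $\partial_{z'}\bar\psi=0$, the Stokes formula gives
$$|\langle\Xi(V-V(z))\varphi_z,\psi\rangle|\lesssim\int_0^y\big(\mathrm I(y')+\mathrm{II}(y')\big)\frac{dy'}{y'},$$
where, with $\Xi$ and $\nabla\Xi$ evaluated at $V(z')-V(z)$,
$$\mathrm I=\frac{y'}{y^{3/2}}\int_{I_z}|\Xi||\psi(z')|\,dx',\qquad\mathrm{II}=\frac1{y^{1/2}}\int_{I_z}|\nabla\Xi|\,y'|V'(z')|\,|\psi(z')|\,dx' .$$
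We have $q>56$ and $\varrho\lesssim1$. By Lemma~\ref{holo}, the $L^2$ average of $\Xi$ over $I_z+iy'$ is $O(\varrho(z)^j)$, and for $j\ge1$ the $L^4$ average of $\nabla\Xi$ is $O(\varrho(z)^{j-1})$. The first two inequalities of the same lemma then give
$$\mathrm I\lesssim\varrho(z)^{j-1}(y'/y)^{1/q}n(y'),\qquad\mathrm{II}\lesssim\varrho(z)^{j-1}n(y').$$
Moreover $y'|V'|\lesssim1$ and $\int_\X(y'|V'|)^2dx'\lesssim y'$. By the H\"older inequality we therefore also have
$$\mathrm{II}\lesssim\varrho(z)^{j-1}(y'/y)^{1/4}.$$
We use this last bound for $y'\le\mu^{-4}y$, and \eqref{psi} with the Cauchy--Schwarz inequality in the other cases. The total is $O(\varrho(z)^{j-1}\mu^{-1}(1+\log\mu)^{1/2})$.
\end{proof}

\subsection{The trapezoid remainder}
For $w\in H^\sigma$ we define $R[w]$ by
\begin{equation}\label{trap}
\Gamma_{F(w)}=\tfrac12\big(\To_{g(w)}\Gamma_w+\Gamma_w\To^-_{g(w)}\big)+\tfrac12\big(\To_{\tilde g(w)}\Gamma_{\bar w}+\Gamma_{\bar w}\To^-_{\tilde g(w)}\big)+R[w].
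\end{equation}

\begin{lemma}\label{rem}
We have $\|ER[w]\|_{\Sc_1}\lesssim S^\delta\mu^{-1}J_{p-2}+\ell$ and $\|R[b]\|_{\Sc_1}\lesssim\ell$.
\end{lemma}

\begin{proof}
With $\{\cdot,\cdot\}$ the anticommutator, $R[w]=\Pi R_0\Pi_-$, where
$$R_0=[\Pi,F(w)]-\tfrac12\{g(w),[\Pi,w]\}-\tfrac12\{\tilde g(w),[\Pi,\bar w]\}.$$
The kernel of $R_0$ at $(x_1,x_2)$ is that of $\Pi$ multiplied by $\mathfrak t(w(x_1),w(x_2))$, where
$$\mathfrak t(\zeta_1,\zeta_2)=F(\zeta_2)-F(\zeta_1)-\tfrac12\big(dF(\zeta_1)+dF(\zeta_2)\big)(\zeta_2-\zeta_1).$$
We decompose $R_0$ into rank one operators, in the manner of \cite{RS}. The integral $\int_0^\infty\hat\varphi(y\xi)\widehat{\varphi'}(y\xi)\,dy/y$ is a nonzero multiple of $\operatorname{sgn}\xi$. So, off the diagonal, the kernel of $\Pi$ is the sum of
\begin{equation}\label{whitney}
c\int_\Omega\varphi_z(x_1)\tilde\varphi_z(x_2)\,d\nu(z)
\end{equation}
and of the kernel of a multiplier $\mathsf m(D)$ with bounded and rapidly decaying symbol. The diagonal plays no role, because $w$ is H\"older continuous.

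The part of $R_0$ coming from $\mathsf m(D)$ is a finite sum of operators $\theta_1\mathsf m(D)\theta_2$. If $\theta_1$ and $\theta_2$ are both $O(1)$ in $L^2$, this is a product of two operators which are $O(1)$ in $\Sc_2$. Otherwise one factor is constant and the other is $O(|w|^{p+1})$. On $\T$ the previous case still applies. On $\R$ we use the Birman--Solomyak inequality \cite[Theorem~4.5]{Si},
$$\|\theta\,\mathsf m(D)\|_{\Sc_1}\lesssim\sum_{n\in\mathbb Z}\|\theta\|_{L^2(n,n+1)}\sum_{n\in\mathbb Z}\|\mathsf m\|_{L^2(n,n+1)},$$
and the Sobolev embedding on unit intervals. In all cases this part is $O(1)$ in $\Sc_1$.

We turn to \eqref{whitney}. The trapezoid rule is exact for quadratic polynomials. So, for each $z$, we may subtract from $F$ its second order Taylor polynomial at $w(z)$ without changing $\mathfrak t$. Since $|d^3F(\zeta)|\lesssim|\zeta|^{p-2}$, it follows that $\mathfrak t(\zeta_1,\zeta_2)$ is a sum of a bounded number of terms
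$$A(z)^{p-2}\,\Xi_1(\zeta_1-w(z))\,\Xi_2(\zeta_2-w(z)),$$
where $\Xi_1$ has order $j\in\{0,1,2,3\}$ and $\Xi_2$ has order $3-j$, uniformly in $z$. Each of them contributes to $\|ER[w]\|_{\Sc_1}$ at most a constant times
\begin{equation}\label{rankone}
\int_\Omega A^{p-2}\big\|E\Pi\big(\Xi_1(w-w(z))\varphi_z\big)\big\|_{L^2}\big\|\Xi_2(w-w(z))\tilde\varphi_z\big\|_{L^2}\,d\nu .
\end{equation}
The $L^q$ averages of $V-V(z)$ and $b-b(z)$ over $I_z$ are $O(\varrho)$ and $O(\beta)$. Hence the second norm is $O((\varrho+\beta)^{3-j})$.

If $j\ge1$, replacing $w-w(z)$ by $V-V(z)$ in the first norm produces an error $O(\beta(\varrho+\beta)^{j-1})$, and Lemma~\ref{gain} bounds what is left by $CS^\delta\mu^{-1}\varrho^{j-1}$. If $j=0$, the first norm is $\lesssim\min(1,S^\delta(\mu\varrho)^{-1})$. In all cases \eqref{rankone} is
$$\lesssim\int_\Omega A^{p-2}\Big(\frac{S^\delta}\mu(\varrho^2+\beta^2)+\beta(\varrho+\beta)\Big)d\nu\lesssim\frac{S^\delta}\mu J_{p-2}+\ell,$$
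by \eqref{beta}. The same decomposition, with $b$ in place of $w$ and without $E$, gives $\|R[b]\|_{\Sc_1}\lesssim1+\ell\int_\Omega\beta^3d\nu\lesssim\ell$.
\end{proof}

\subsection{Estimate of $\cD_2$}
We subtract the identities \eqref{trap} for $w$ and for $b$, noting that $\Gamma_w=\Gamma+\Gamma_b$ and $\Gamma_{\bar w}=\Gamma_{\bar b}$. By \eqref{forced},
$$i\kappa\,\partial_t\Gamma=B\Gamma+\tfrac12\Gamma\To^-_{g(w)}+R[w]+R'+\kappa\Gamma_e,$$
where, with $\theta=g(w)-g(b)$ and $\tilde\theta=\tilde g(w)-\tilde g(b)$,
$$R'=\tfrac12\big(\To_\theta\Gamma_b+\Gamma_b\To^-_\theta+\To_{\tilde\theta}\Gamma_{\bar b}+\Gamma_{\bar b}\To^-_{\tilde\theta}\big)-R[b]-\Gamma_{f-F(b)} .$$
The operators $\Gamma_b$ and $\Gamma_{\bar b}$ are $O(1)$ in $\Sc_2$. They are unchanged by composition with $1_{|D|\le2M}$ on either side. Since $|\theta|\lesssim\ell|V|+|V|^p$, \eqref{high} gives
$$\|\theta\,1_{|D|\le2M}\|_{\Sc_2}\lesssim M^{1/2}\|\theta\|_{L^2}\lesssim\ell,$$
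and the same holds for $\tilde\theta$. With \eqref{r3} and Lemma~\ref{rem} we get $\|R'\|_{\Sc_1}\lesssim\ell$.

The operator $\To^-_{g(w)}$ is self-adjoint, so it drops out of $\partial_t(\Gamma\Gamma^*)$. Hence $\cD_2$ is the sum of $-i\kappa(R[w]+R'+\kappa\Gamma_e)\Gamma^*$ and its adjoint. Using $\|\Gamma^*E\|\le\lambda^{-1}$, \eqref{hankel} and Lemma~\ref{rem}, we obtain
\begin{align*}
\lambda^2\|E\cD_2E\|_{\Sc_1}&\lesssim\lambda\|ER[w]\|_{\Sc_1}+\lambda\|R'\|_{\Sc_1}+\lambda^2\|\Gamma_e\|_{\Sc_2}\|\Gamma\|_{\Sc_2}\\
&\lesssim S^\delta\frac\lambda\mu J_{p-2}+\ell\lambda+\lambda^2\|e\|_\cH .
\end{align*}
Together with \eqref{D1final}, this proves Proposition~\ref{lax}. \qed

\end{document}
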